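\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\hH}{\widehat{H}}
\newcommand{\LG}{{}^LG}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
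\newcommand{\tphi}{\widetilde{\varphi}}

\title[Conjugate self-duality of distinguished $L$-packets]{Conjugate self-duality of distinguished $L$-packets for Galois pairs and other symmetric pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a connected reductive group over a non-archimedean local field in which $2\neq0$, let $\theta$ be an involution of $G$, and set $H=(G^\theta)^\circ$. A conjecture of Lapid and Prasad says that the $L$-packet of an irreducible $H$-distinguished representation is stable under $\pi\mapsto\pi^\vee\circ\theta$. We define $L$-packets from the Fargues--Scholze parameters and the Langlands classification. We then prove the conjecture for all Galois pairs, which is the case put forward by Prasad, and more generally whenever $G/H$ satisfies a temperedness inequality. For an arbitrary pair we prove it for tempered representations, and at the level of semisimple parameters for all representations. Finally, for Galois pairs, we show that the semisimple parameter is a base change from the opposition group, as predicted by Prasad.
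\end{abstract}

\maketitle

\section{Introduction}\label{section intro}

Let $G$ be a connected reductive group over a non-archimedean local field $F$ with $\mathrm{char}(F)\neq2$. Let $\theta$ be an $F$-rational involution of $G$, and $H$ the identity component of its group of fixed points. An irreducible smooth representation $\pi$ of $G(F)$ is \emph{distinguished} if $\Hom_{H(F)}(\pi,\mathbb{C})\neq0$. We put
\[\pi^*=\pi^\vee\circ\theta .\]
When $G=\mathrm{Res}_{E/F}H_E$ for a quadratic extension $E/F$, Prasad conjectured that a distinguished $\pi$ lies in the same $L$-packet as $\pi^*$. He also conjectured that, once distinction is twisted by a certain quadratic character $\omega$, the parameter of $\pi$ is a base change from a form $H^{\op}$ of $H$ (\cite[Conjecture 2]{Pr}). Lapid extended the first prediction to all involutions (see \cite{Gl} and \cite{Ka}), and it is now called the Lapid--Prasad conjecture.

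The known cases concern special groups or special representations. For general linear groups and their inner forms we mention \cite{Fl}, \cite{JR}, \cite{Guo}, \cite{FLO}, \cite{BM}, \cite{ALMSY} and the recent \cite{DS}. For Galois pairs there are results on generic representations of quasi-split classical groups (\cite{MO}) and on regular supercuspidal representations (\cite{Zh}, \cite{Wa}). Galois pairs over $\mathbb{R}$ are treated in \cite{Gl}, and analogues over finite fields in \cite{Ka} and \cite{Da}.

In this paper $G$ and the residual characteristic are arbitrary. Fargues and Scholze (\cite{FS}) attach a semisimple parameter $\varphi_\pi$ to $\pi$. We group tempered representations into $L$-packets according to this parameter, and the others through the Langlands classification. These are the usual $L$-packets for any local Langlands correspondence compatible with \cite{FS} (Remark \ref{remark packets}). We prove the following.
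\begin{enumerate}
\item For every symmetric pair and every distinguished $\pi$, one has $\varphi_{\pi^*}=\varphi_\pi$ (Theorem \ref{theorem semisimple}). This gives the Lapid--Prasad conjecture for tempered representations.
\item The conjecture holds for all irreducible representations when the pair is almost tempered in the sense of Definition \ref{definition almost tempered} (Theorem \ref{theorem packets}). This includes every Galois pair.
\item For a Galois pair and an $\omega$-distinguished $\pi$, the conclusion of the conjecture still holds, and $\varphi_\pi$ is a base change from $H^{\op}$ (Theorem \ref{theorem Galois}).
\end{enumerate}
Thus Prasad's first prediction is settled for all reductive groups. Two things are obtained for the semisimple parameter only: the base change statement, and Lapid's extension for non-tempered representations of the pairs listed in Remark \ref{remark exceptions}.

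Our argument has some parallels with the paper \cite{BM} of Broussous and Matringe on inner forms of $\GL_n$. These groups generally have no anti-involution realizing the contragredient, and the idea of \cite{BM} is to import the missing symmetry from the split form. For double cosets this is done by Galois descent. For a cuspidal representation, they globalize it together with its period, observe self-duality at the places where the group splits, and return to the original place by strong multiplicity one. Mackey theory for standard modules then gives the general case.

A general group has no strong multiplicity one theorem, and we work on the Fargues--Fontaine curve. The period becomes a sheaf on the stack of $G$-bundles. The closed points of the curve play the part of the auxiliary places, and the pair splits at each of them because the residue fields are algebraically closed. In Section \ref{section criterion} we show that certain cohomology classes at such a point force $\varphi_\pi$ to fix a tensor. In Section \ref{section semisimple} we construct enough classes for split pairs and descend the result to $F$. Section \ref{section packets} deals with standard modules, and Section \ref{section Galois} with base change.

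Several ingredients have earlier sources. Our classes are essentially the degree zero part of the Plancherel algebra of Ben-Zvi, Sakellaridis and Venkatesh (\cite{BZSV}, building on \cite{GN}), and the principle that this algebra acts on the period sheaf is theirs. Period sheaves on the Fargues--Fontaine curve are studied by Takaya and Lin in \cite{TL}. The algebra in the proof of Theorem \ref{theorem criterion} is a variant of a construction in \cite{LZ}. Lemma \ref{lemma parity} is an algebraic form of a fixed point theorem of Bredon (\cite[Chapter VII]{Br}). Proposition \ref{proposition standard} is in the spirit of \cite{Gu} and \cite{Gl}, and uses the orbit analysis of \cite{Of}.

\section{Notation and preliminaries}\label{section notation}

We write $W$ for the Weil group of $F$ and $\mathbb{F}_q$ for its residue field, and we fix a prime $\ell\nmid q$. Let $K$ be the completion of $\overline{\mathbb{Q}}_\ell$ and $\mathcal{O}$ its ring of integers. We identify $K$ with $\mathbb{C}$ as an abstract field, which fixes $\sqrt q\in\mathcal{O}$.

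The dual group $\hG$ is taken over $K$, with a pinning whose torus is $\widehat T$. We write $\LG=\hG\rtimes Q$, where $Q$ is a finite quotient of $W$. We denote by $C$ the pinned Chevalley involution, and by $2\rho:\mathbb{G}_m\to\widehat T$ the sum of the positive roots of $G$. A representation of $\hG$ is \emph{even} if $2\rho(-1)$ acts trivially on it.

We shall use three results of invariant theory. They are taken from \cite{Lu}, from \cite{Ri}, and from \cite{Vi} and \cite{Ma} respectively.

\begin{lemma}\label{lemma invariants}
Let $\Gamma'\subset\Gamma$ be reductive groups, possibly disconnected, over an algebraically closed field of characteristic zero.
\begin{enumerate}
\item Let $v$ and $x$ be vectors of a representation of $\Gamma$ at which all invariant polynomials agree. If the orbit of $v$ is closed, then the stabilizer of $x$ is conjugate to a subgroup of the stabilizer of $v$.
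\item A tuple in $\Gamma^m$ has a closed orbit under conjugation by $\Gamma^\circ$ if and only if the group it generates has reductive Zariski closure.
\item The image of $\Gamma'^m$ in $\Gamma^m/\!/\Gamma^\circ$ is closed.
\end{enumerate}
\end{lemma}

\subsection{Symmetric pairs}

Let $(G,H,\theta)$ be as in the introduction. The involution $\theta$ induces a pinned automorphism $\widehat\theta$ of $\hG$, and we set
\[\alpha=C\circ\widehat\theta .\]
This automorphism commutes with $W$, so it extends to $\LG$ by the identity on $Q$.

Simple factors are always taken over a separable closure of $F$. We call a simple factor of $G$ \emph{inactive} if $\alpha$ is the identity on the corresponding factor of $\hG$, and \emph{active} otherwise. Let $G_1$ be the product of the active factors and $G_2$ that of the inactive ones. Both are $\theta$-stable and defined over $F$.

For a cocharacter $\xi$ of $G$, let $\rho_G(\xi)$ be half the sum of the positive weights of $\xi$ in $\mathrm{Lie}(G)$, counted with multiplicity.

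\begin{definition}\label{definition almost tempered}
The pair $(G,H)$ is \emph{almost tempered} if $2\rho_H(\xi)\leq\rho_G(\xi)$ for all $F$-rational cocharacters $\xi$ of $H\cap G_1$.
\end{definition}

\begin{example}\label{example Galois}
A \emph{diagonal pair} has $G=H\times H$, with $\theta$ exchanging the factors. A \emph{Galois pair} has $G=\mathrm{Res}_{E/F}H_E$, with $\theta$ the Galois conjugation; it becomes diagonal over $E$. In both cases $2\rho_H=\rho_G$, so the pair is almost tempered.
\end{example}

\begin{remark}\label{remark exceptions}
The inequality is the temperedness criterion of Benoist and Kobayashi. By \cite{BK} it holds when $\theta$ sends some geometric Borel subgroup to an opposite one. Suppose that $\theta$ is not the identity on any simple factor. By the classification of involutions, the pair is then almost tempered unless it has a factor of one of the following types:
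\[(\mathfrak{sl}_{a+b},\mathfrak{s}(\mathfrak{gl}_a\times\mathfrak{gl}_b)),\ b-a\geq2;\qquad
(\mathfrak{so}_{2n},\mathfrak{so}_{n-k}\times\mathfrak{so}_{n+k}),\ k\geq3\text{ odd};\]
\[(\mathfrak{so}_{2n},\mathfrak{gl}_n),\ n\text{ odd};\qquad(\mathfrak{e}_6,\mathfrak{so}_{10}\times\mathfrak{gl}_1).\]
This list is not used in the proofs.
\end{remark}

\subsection{Reminder on the work of Fargues and Scholze}\label{subsection FS}

All v-stacks are over $\overline{\mathbb{F}}_q$. We write $\Lambda$ for one of the rings $\mathcal{O}/\ell^n$, and $D(Y)$ for the derived category of \'etale $\Lambda$-sheaves of \cite{Sch}. All functors are derived. Let $\Sigma$ be the diamond attached to a completed algebraic closure of $F$. It is a geometric point of the space $\mathrm{Div}^1$ of degree one divisors on the curve, and $W$ acts on $\Sigma$ over $\mathrm{Div}^1$. The divisor at which a bundle is modified is called a \emph{leg}.

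\smallskip\noindent\emph{Geometric Satake} (\cite[Chapter VI]{FS}). A representation $V$ of $\hG$ on a finite free $\mathcal{O}$-module gives an $L^+G$-equivariant complex $\cS_V$ on the affine Grassmannian $\Gr_G$ over $\Sigma$. Its cohomology is $V\otimes\Lambda$, graded by $2\rho$. If $V$ is a representation of $\LG$, then $\cS_V$ descends to $\mathrm{Div}^1$, and in degree zero this identification is $W$-equivariant.

Tensor products correspond to convolution. With two independent legs, that is over $\Sigma^2$, the convolutions of $\cS_V$ and $\cS_{V'}$ in the two orders are canonically isomorphic, and their cohomology is the constant sheaf $V\otimes V'\otimes\Lambda$. For even $V$ and $V'$ these isomorphisms are the obvious ones where the legs are distinct. On the diagonal they give the commutativity constraint and the monoidal structure of the fibre functor.

The construction, with the pinning of $\hG$, is compatible with isomorphisms, with products, and with $G\to G_{\ad}$. The last map identifies each component of $\Gr_G$ with a component of $\Gr_{G_{\ad}}$. Finally, the Verdier dual of $\cS_V$ is of the form $\cS_{V'}$. By \cite[Proposition VI.12.1]{FS}, the Poincar\'e pairing between $V$ and $V'$ satisfies
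\begin{equation}\label{equation dagger}
\langle gx,g^\dagger y\rangle=\langle x,y\rangle,\quad\text{where }g^\dagger=tC(g)t^{-1}\text{ and }t=2\rho(\sqrt{-1}).
\end{equation}

\smallskip\noindent\emph{Hecke operators} (\cite[Corollary V.2.3 and Section IX.2]{FS}, \cite[Theorem 19.5]{Sch}). Pullback from $\Bun_G$ to its product with a geometric point is an equivalence on $D(-)$, and pullback to $\Bun_G\times\Sigma^2$ is fully faithful. Let $h_1,h_2$ be the two projections of the Hecke stack with leg $\Sigma$. The functors
\[T_V=h_{2!}(h_1^*(-)\otimes\cS_V)\]
define an action of the representations of $\hG$ on $D(\Bun_G)$. We orient modifications so that the fibres of $h_2$ are forms of $\Gr_G$. The other choice would compose all parameters with $C$, which does not affect the results stated in the introduction.

If $V$ is a representation of $\LG$, descent to $\mathrm{Div}^1$ gives an automorphism $w_V$ of $T_V$ for each $w\in W$. These automorphisms are natural in $V$ and compatible with tensor products. When $\hG$ acts trivially on $V$, they come from the action of $Q$ on $V$. The commutativity isomorphism $T_VT_{V'}\simeq T_{V'}T_V$ intertwines the two automorphisms induced by $w_V$.

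\smallskip\noindent\emph{Parameters} (\cite[Sections VIII.4, IX.4, IX.5 and Theorem I.9.6]{FS}). A function $f\in K[(\LG)^m]^{\hG}$ is a sum of functions $\iota'\circ(g_1,\dots,g_m,1)\circ\iota$, where $\iota:K\to V_1\otimes\dots\otimes V_{m+1}$ and $\iota':V_1\otimes\dots\otimes V_{m+1}\to K$ are $\hG$-linear. After scaling $f$ we may take these data over $\mathcal{O}$. For $\gamma\in W^m$, the excursion operator $z_{f,\gamma}$ is the corresponding sum of the operators $T_{\iota'}\circ(\gamma_1,\dots,\gamma_m,1)\circ T_\iota$.

On the open substack $[*/G(F)]$ of $\Bun_G$ it acts through an element of the Bernstein centre of $G(F)$ over $\mathcal{O}$. This element acts on an irreducible $\pi$ by
\[f(\varphi_\pi(\gamma_1),\dots,\varphi_\pi(\gamma_m)).\]
The semisimple parameter $\varphi_\pi:W\to\LG$ is defined up to $\hG$-conjugacy. Its image is finitely generated and has reductive Zariski closure. The map $\pi\mapsto\varphi_\pi$ is compatible with twists, normalized parabolic induction, Weil restriction, and homomorphisms which induce an isomorphism of adjoint groups. Moreover $\varphi_{\pi^\vee}=C\circ\varphi_\pi$, so that $\varphi_{\pi^*}=\alpha\circ\varphi_\pi$.

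\section{Period vectors and parameters of distinguished representations}\label{section criterion}

In this section $H$ is any connected reductive $F$-subgroup of $G$. We explain how information at one point of the curve constrains the parameters of the $H$-distinguished representations.

\subsection{Period classes}

The map $\Gr_H\to\Gr_G$ is a closed immersion (\cite[Lemma 19.1.5]{SW}). We define $T^H_V$ by the same formula as $T_V$, using modifications of $H$-bundles and the restriction of $\cS_V$. This operator makes sense both on $\Bun_H\times\Sigma$ and on $[\Sigma/L^+H]$. On the second stack, $T_V^H\Lambda$ is $R\Gamma(\Gr_H,\cS_V)$ with its equivariant structure.

\begin{definition}
Let $V$ be even. A \emph{period class} of $V$ is a system of morphisms
\[a:T_V^H\Lambda\to\Lambda\quad\text{on }[\Sigma/L^+H],\]
compatible as $n$ varies and fixed by a subgroup of finite index of $W$. We attach to it the linear form $\cl(a)$ on $V$ which vanishes in non-zero degrees and is given in degree zero by
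\[H^0(\Gr_G,\cS_V)\to H^0(\Gr_H,\cS_V)\xrightarrow{a}\Lambda .\]
From now on we invert $\ell$ in the module of period classes. The vectors $\cl(a)\in V^*$ are called \emph{period vectors}.
\end{definition}

Period classes form a $K$-vector space, contravariant in the even representation $V$ over $K$. For the trivial representation this space is $K$ and $\cl$ is the identity. Nothing changes if $F$ is replaced by a finite separable extension.

Take classes $a$ and $a'$ of $V$ and $V'$. By proper base change, $T^H_{V\otimes V'}\Lambda$ is the direct image of the twisted product of $\cS_V$ and $\cS_{V'}$ from the stack of chains of $G$-bundles
\[\mathcal{E}_0\dashrightarrow\mathcal{E}_1\dashrightarrow\mathcal{E}_2\]
whose composite is given as a modification of $H$-bundles. The chains of $H$-bundles form a closed substack. Restriction to it gives a morphism $\mathrm{res}:T^H_{V\otimes V'}\Lambda\to T^H_VT^H_{V'}\Lambda$, and we put
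\[aa'=a\circ T_V^H(a')\circ\mathrm{res}.\]

The morphism $a\circ T^H_V(a')$ is also defined with two independent legs. Where the legs are distinct, a chain ending at $\mathcal{E}_2$ is just a pair of modifications of $\mathcal{E}_2$. There the K\"unneth formula gives
\begin{equation}\label{equation Kunneth}
T^H_VT^H_{V'}\Lambda=T^H_V\Lambda\otimes T^H_{V'}\Lambda,\qquad a\circ T^H_V(a')=a\otimes a'.
\end{equation}

\begin{lemma}\label{lemma product}
One has $\cl(aa')=\cl(a)\otimes\cl(a')$. Consequently a $\hG$-equivariant polynomial map sends tuples of period vectors to period vectors.
\end{lemma}
\begin{proof}
Work over $\Sigma^2$ with $\mathcal{E}_2$ trivial. Restriction to chains of $H$-bundles, followed by $a\circ T^H_V(a')$, gives a morphism from the degree zero cohomology of the convolution to $\Lambda$. This is a morphism of constant sheaves on the connected space $\Sigma^2$. It equals $\cl(aa')$ on the diagonal, and $\cl(a)\otimes\cl(a')$ at distinct legs by (\ref{equation Kunneth}). The second assertion follows because period vectors are also stable under sums and $\hG$-linear maps.
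\end{proof}

\begin{definition}
A reductive subgroup $S\subset\hG$ containing $2\rho(-1)$ is \emph{admissible} if every $S$-fixed vector in a representation of $\hG$ is a period vector.
\end{definition}

\begin{lemma}\label{lemma closed orbit}
If a period vector $v$ has a closed orbit, its stabilizer $S$ is admissible.
\end{lemma}
\begin{proof}
The group $S$ is reductive because the orbit is affine. An $S$-fixed vector is the value at $v$ of an equivariant morphism on the orbit. By complete reducibility this morphism extends to an equivariant polynomial map, and Lemma \ref{lemma product} applies.
\end{proof}

\subsection{The action on the period sheaf}

Let $p:\Bun_H\to\Bun_G$ be the natural map and set $X=G/H$. The fibre of $p$ over a bundle $\mathcal{E}$ is the space of sections of $\mathcal{E}\times^GX$. Since $X$ is a closed orbit in a representation of $G$, this fibre is closed in a Banach--Colmez space. Hence $p$ is representable in locally spatial diamonds, compactifiable and locally of finite dimension (\cite[Proposition II.2.16 and Theorem IV.4.2]{FS}), and the functor $p_!$ of \cite[Section 22]{Sch} is defined. We put
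\[\cP=p_!\Lambda .\]
By base change, the restriction of $\cP$ to $[*/G(F)]$ is the representation $C_c^\infty(X(F),\Lambda)$.

The Hecke stack of $H$ is closed in the stack of $G$-modifications whose source is an $H$-bundle. Restriction to it gives a natural transformation $r:T_Vp_!\to p_!T_V^H$. By Beauville--Laszlo gluing and base change, a period class $a$ pulls back to a morphism $T^H_V\Lambda\to\Lambda$ on $\Bun_H\times\Sigma$. We define
\[c(a)=p_!(a)\circ r:T_V\cP\to\cP .\]

\begin{proposition}\label{proposition action}
The map $c$ is linear and natural in $V$, and sends the class $1$ of the trivial representation to the identity. Moreover:
\begin{enumerate}
\item $c(aa')=c(a)\circ T_V(c(a'))$;
\item the isomorphism $T_VT_{V'}\simeq T_{V'}T_V$ identifies $c(a)\circ T_V(c(a'))$ with $c(a')\circ T_{V'}(c(a))$;
\item if $V$ is a representation of $\LG$ and $a$ is fixed by $W$, then $c(a)\circ w_V=c(a)$ for all $w\in W$.
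\end{enumerate}
\end{proposition}
\begin{proof}
The first sentence is clear. Assertion (3) holds by transport of structure, since all the stacks and the transformation $r$ are defined over $\mathrm{Div}^1$.

By naturality of $r$, the morphism $c(a)\circ T_V(c(a'))$ is the composite
\begin{equation}\label{equation composite}
T_VT_{V'}\cP\longrightarrow p_!T^H_VT^H_{V'}\Lambda\xrightarrow{p_!(a\circ T^H_V(a'))}\cP .
\end{equation}
The first arrow is restriction from the chains in which $\mathcal{E}_0$ is an $H$-bundle to the chains of $H$-bundles. We may restrict first to the chains whose composite is a modification of $H$-bundles. This first step is $r$ for $V\otimes V'$, and the remaining step is $\mathrm{res}$. This proves (1).

For (2), let the legs be independent. The two morphisms and the commutativity isomorphism are then defined on $\Bun_G\times\Sigma^2$, between objects pulled back from $\Bun_G$. By full faithfulness they are themselves pulled back from $\Bun_G$. So the equality may be checked at any geometric point of $\Sigma^2$, and we choose one with distinct legs. There the chains in the two orders are canonically identified, compatibly with the first arrow of (\ref{equation composite}). By (\ref{equation Kunneth}), the second arrow is $p_!(a\otimes a')$ for both orders.
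\end{proof}

\subsection{The criterion}

The next result takes the place of strong multiplicity one.

\begin{theorem}\label{theorem criterion}
Let $S\subset\hG$ be admissible and $W$-stable. If $\pi$ is an irreducible $H$-distinguished representation, then a conjugate of $\varphi_{\pi^\vee}$ takes its values in $S\rtimes Q$.
\end{theorem}
\begin{proof}
The variety $\LG/(S\rtimes Q)$ is affine. Hence there are an even representation $V$ of $\LG$ and a vector $v\in V^*$ with closed orbit and stabilizer $S\rtimes Q$. By admissibility $v=\cl(a)$ for some class $a$. Averaging over the finite $W$-orbit of $a$, we may assume that $a$ is fixed by $W$.

Consider the product over $n$ of the categories $D(\Bun_G)$ with coefficients in $\mathcal{O}/\ell^n$, and invert $\ell$ in its groups of morphisms. This is a $K$-linear category on which the representations of $\hG$ over $K$ act, and $\cP$ is an object of it. In this category put
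\[\cA=\bigoplus_{U\text{ irreducible}}U\otimes\Hom(T_U\cP,\cP).\]
Then $\Hom_{\hG}(U,\cA)=\Hom(T_U\cP,\cP)$ for every representation $U$ of $\hG$. The rule $(b,b')\mapsto b\circ T_U(b')$ makes $\cA$ an associative algebra with an action of $\hG$. Since $T_{U'^*}$ is adjoint to $T_{U'}$, we have
\[\Hom(T_U\cP,T_{U'}\cP)=(\Hom_K(U,U')\otimes\cA)^{\hG}.\]
So these morphisms are matrices with entries in $\cA$. Composition is matrix multiplication, the matrix of $T_{U''}(b)$ is $1\otimes b$, and a $\hG$-linear map $U\to U'$ is its own matrix.

For a representation $U$ of $\LG$ and $w\in W$, let $\Phi_U(w)$ be the matrix of $w_U$ on $T_U\cP$. By compatibility with the commutativity isomorphism, the matrix of $w_U$ on $T_UT_{U'}\cP$ is $\Phi_U(w)\otimes1$. The naturality of $w_U$ with respect to all morphisms $T_{U'}\cP\to\cP$ now says that the entries of $\Phi_U(w)$ are central in $\cA$. We also get $\Phi_{U\otimes U'}(w)=\Phi_U(w)\otimes\Phi_{U'}(w)$. By Tannaka duality, these matrices come from a point $\Phi(w)$ of $\LG$ with values in the centre of $\cA$. By its definition, $z_{f,\gamma}$ acts on $\cP$ by
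\[f(\Phi(\gamma_1),\dots,\Phi(\gamma_m))\in\cA^{\hG}=\mathrm{End}(\cP).\]

Let $x\in V^*\otimes\cA$ be the matrix of $c(a)$. Its entries commute by Proposition \ref{proposition action} (2). Together with the entries of all $\Phi_U(w)$, they generate a commutative ring $R$. By Proposition \ref{proposition action} (3), every $\Phi(w)$ fixes $x$. Let $e$ be a homogeneous $\hG$-invariant polynomial of degree $k$ on $V^*$, viewed as a map $K\to V^{\otimes k}$. The class $e^*(a^k)$ of the trivial representation is a scalar, so Proposition \ref{proposition action} (1) and Lemma \ref{lemma product} give
\[e(x)=c(e^*(a^k))=\cl(e^*(a^k))=e(v).\]

Specialize at any geometric point of $\mathrm{Spec}(R)$. By Lemma \ref{lemma invariants} (1), the elements $\Phi(w)$ become simultaneously conjugate into $S\rtimes Q$. The conjugating element can be taken in $\hG$, because $S\rtimes Q$ meets every component of $\LG$. Therefore, if $f\in K[(\LG)^m]^{\hG}$ vanishes on $(S\rtimes Q)^m$, then $z_{f,\gamma}$ lies in every prime ideal of $R$, and is nilpotent on $\cP$.

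This means that some operator $\ell^kz_{f,\gamma}^N$ kills $\cP$ for all $n$. It then kills $C_c^\infty(X(F),\mathcal{O})$, which is $\ell$-adically separated. The orbit $G(F)/H(F)$ is open and closed in $X(F)$, and $\pi^\vee$ is a quotient of $C_c^\infty(G(F)/H(F),K)$. Writing $\varphi=\varphi_{\pi^\vee}$, we conclude that $f(\varphi(\gamma_1),\dots,\varphi(\gamma_m))=0$ for every such $f$.

Choose the $\gamma_i$ so that the $\varphi(\gamma_i)$ generate $\varphi(W)$. By Lemma \ref{lemma invariants} (3), this tuple has the same $\hG$-invariants as a tuple in $(S\rtimes Q)^m$, which we may take with closed $S^\circ$-orbit. By Lemma \ref{lemma invariants} (2), both tuples have closed $\hG$-orbits. Hence they are conjugate.
\end{proof}

\section{Invariance of the semisimple parameter}\label{section semisimple}

We return to symmetric pairs. Our aim is to find an admissible subgroup on which $\alpha$ acts by conjugation. We do this for split diagonal pairs and split simple groups, and then descend to a general pair over $F$.

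\subsection{Diagonal pairs}

\begin{lemma}\label{lemma diagonal}
For the pair $(H\times H,H)$, the group $S=\{(g,g^\dagger),\ g\in\hH\}$ is admissible, and $\alpha$ acts on it by $\Ad(t,t)$.
\end{lemma}
\begin{proof}
Let $V$ be an irreducible representation of $\hH$, and let $\cS_{V'}$ be the Verdier dual of $\cS_V$. The restriction of $\cS_{V\boxtimes V'}$ to the diagonal $\Gr_H$ is $\cS_V\otimes\cS_{V'}$. Evaluation followed by the trace map is a period class, and its period vector is the Poincar\'e pairing. By (\ref{equation dagger}) and Schur's lemma, every $S$-fixed vector in an irreducible representation of $\hH\times\hH$ is a multiple of such a pairing.

For the last assertion, note that $\alpha(g,g')=(Cg',Cg)$, that $C(t)=t$, and that $t^2$ is central.
\end{proof}

\subsection{Simple groups}

Here $G$ is split, adjoint and simple, and $\alpha\neq1$. We enlarge $F$ whenever convenient. The group $\hG$ is $\SL_n$ with $n\geq3$, or $\Spin_{2m}$ with $m\geq4$, or the simply connected group $E_6$. Let $T_0=(\widehat T^\alpha)^\circ$.

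We use the following representations $U$, which are minuscule and even. We write $U_0$ for the subspace fixed by $2\rho$.
\[
\begin{array}{c|c|c}
\hG&U&\text{weights of }U_0\\ \hline
\SL_n&\wedge^2K^n&e_i+e_{n+1-i},\ 1\leq i\leq n/2\\
\Spin_{2m}&K^{2m}&\pm e_m\\
E_6&K^{27}&\text{three weights with sum zero}\\
\SL_{2m+1}&K^{2m+1}&e_{m+1}
\end{array}
\]
For $\Spin_8$ we take the eight-dimensional representation whose highest weight is fixed by $\alpha$. In each row the twist of $U$ by $\alpha$ is $U^*$, so $\widehat\theta$ fixes the highest weight of $U$. Every weight $\mu$ of $U_0$ is trivial on $T_0$, that is $\alpha\mu=-\mu$. For $E_6$ this holds because the non-zero weights of $T_0$ in $U$ are roots of $F_4$, and these are non-trivial on $2\rho$.

\begin{lemma}\label{lemma parity}
Let $\theta$ be an involution of a smooth projective variety $Y$ over an algebraically closed field. Let $Z$ be a closed subvariety of half the dimension of $Y$. If the intersection number $Z\cdot\theta Z$ is odd, then $Z$ meets $Y^\theta$.
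\end{lemma}
\begin{proof}
This number is the degree of the intersection product of $Z\times Z$ with the graph of $\theta$ in $Y\times Y$. Both subvarieties are stable under the exchange of factors, which acts freely off the diagonal. If $Z$ misses $Y^\theta$, their intersection is projective and misses the diagonal. The intersection product is then the pullback, by an \'etale double cover, of a zero-cycle on a proper scheme. So its degree is even.
\end{proof}

\begin{lemma}\label{lemma minuscule}
In each row, $U_0$ contains a period vector all of whose weight components are non-zero.
\end{lemma}
\begin{proof}
Put $V=U^*$. Then $\cS_V=\Lambda[2d](d)$ on a $\theta$-stable flag variety $Y\subset\Gr_G$ of even dimension $2d$. The weight lines of $V_0=H^{2d}(Y)(d)$ are spanned by the classes of the Schubert varieties of dimension $d$.

We first check that $Y^\theta\subset\Gr_H$. Since $2$ is invertible, $\mathrm{Lie}(H)$ surjects onto each tangent space of $Y^\theta$. So the components $Y_i$ of $Y^\theta$ are closed $H$-orbits, and each contains a point fixed by a maximal torus $T_H$ of $H$. The centralizer $T$ of $T_H$ is a maximal torus of $G$ (see \cite{HW}). The fixed point is therefore the point of $\Gr_G$ attached to a cocharacter of $T$. This cocharacter is $\theta$-fixed, hence lies in $X_*(T_H)$, and so $Y_i\subset\Gr_H$.

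Let $\eta$ be the equivariant first Chern class of the anticanonical bundle of $Y$, which is ample. Restriction, cup product and the trace maps define a period class whose period vector is
\[y\longmapsto\sum_{\dim Y_i\geq d}\int_{Y_i}y\cup\eta^{\dim Y_i-d}.\]
We must show that this form is non-zero on each Schubert variety $Z_\mu$ of dimension $d$.

The Poincar\'e dual of $Z_\mu$ is $Z_{w_0\mu}$, where $w_0$ is the longest element of the Weyl group. On the other hand $\theta Z_\mu$ is a translate of $Z_{\widehat\theta\mu}$, and $\widehat\theta\mu=-w_0\alpha\mu=w_0\mu$. Hence $Z_\mu\cdot\theta Z_\mu=1$, and every translate of $Z_\mu$ meets $Y^\theta$ by Lemma \ref{lemma parity}. A general translate meets each $Y_i$ in the expected dimension or not at all (\cite{Kl}). So all terms of the sum are non-negative on $Z_\mu$, and at least one is positive.
\end{proof}

\begin{proposition}\label{proposition simple}
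There are an $\alpha$-stable admissible subgroup $S\subset\hG$ and an element $u\in T_0$ such that $\alpha=\Ad(u)$ on $S$.
\end{proposition}
\begin{proof}
Some automorphism of $G$ preserves $H$ and induces $\alpha$. Indeed, if $\theta$ is outer, then $\alpha\neq1$ forces $C=1$, and we take $\theta$ itself. Otherwise $\theta=\Ad(s)$ with $s^2=1$, and we take a Chevalley automorphism which inverts a maximal torus containing $s$. Fix an isomorphism $J:U\to U^*$ with $J(gv)=\alpha(g)J(v)$. By transport of structure, $J$ sends period vectors to period vectors.

Let $U$ be in one of the first three rows. Write the vector of Lemma \ref{lemma minuscule} as $v=\sum v_i$, with $v_i$ of weight $\mu_i$. Then $Jv_i$ has weight $-\mu_i$, so that $d_i=\langle Jv_i,v_i\rangle\neq0$. We first arrange that all $d_i$ equal $1$.

Normalize the invariant form on $\mathrm{Lie}(\hG)$ so that roots have squared length $2$. In each of the three rows we have $(\mu_i,\mu_j)=2\delta_{ij}+\kappa$ for a constant $\kappa$. Define $y\in\mathrm{Lie}(\hG)$ by $(y,y')=\langle Jv,y'v\rangle$ for all $y'$. It is fixed by $2\rho$, so it lies in $\mathrm{Lie}(\widehat T)$, and
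\[\mu_i(y)=2d_i+\kappa\sum_jd_j .\]
Thus $\mu_i(y)=\mu_j(y)$ implies $d_i=d_j$, and there is a polynomial $f$ with $f(\mu_i(y))^2d_i=1$ for all $i$. By Lemma \ref{lemma product}, $f(y)v$ is a period vector. We replace $v$ by it.

Suppose that $\hG$ is $\SL_{2m}$, $\Spin_{2m}$ or $E_6$. Let $N$ be the Pfaffian, the quadratic form or the cubic form on $U$. Its restriction to $U_0$ is a non-zero multiple of the product of the coordinates, so $N(v)\neq0$. The non-zero level sets of $N$ are single orbits. The stabilizer $S$ of $v$ is therefore admissible by Lemma \ref{lemma closed orbit}. It is $\mathrm{Sp}_{2m}$, $\Spin_{2m-1}$ or $F_4$, and $T_0$ is a maximal torus of it.

The differential $dN(v)$ lies in $(U^*)_0$ and takes the value $N(v)$ on each $v_i$. Hence $dN(v)=N(v)Jv$. So $S$ fixes $Jv$, whose stabilizer is $\alpha(S)$, and we get $S=\alpha(S)$.

Suppose now that $\hG=\SL_{2m+1}$. The last row gives a period vector $v'$ of weight $e_{m+1}$, and hence a period vector $Jv'$ in the dual space. The pair $(v',Jv')$ has a closed orbit, with $\alpha$-stable stabilizer $\SL_{2m}$. The vector $v$ lies in the summand $\wedge^2K^{2m}$ of $U$ and has non-zero Pfaffian. So the triple $(v',Jv',v)$ has a closed orbit, and its stabilizer $S=\mathrm{Sp}_{2m}$ has maximal torus $T_0$. The argument with the Pfaffian shows again that $S=\alpha(S)$.

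In all cases $\alpha$ is an automorphism of the connected reductive group $S$ which is trivial on the maximal torus $T_0$. It is therefore conjugation by an element of $T_0$.
\end{proof}

\subsection{Descent to an arbitrary pair}

\begin{proposition}\label{proposition descent}
For any symmetric pair over $F$, there are a $W$-stable admissible subgroup $S\subset\hG$ and a $W$-fixed element $u\in\hG$ such that $\alpha=\Ad(u)$ on $S\rtimes Q$. The element $u$ centralizes the inactive factors of $\hG$.
\end{proposition}
\begin{proof}
Over a splitting field, $G_{\ad}$ is a product of blocks $B_i$. Each block is either a $\theta$-stable simple factor or a product of two factors exchanged by $\theta$. The image $\overline H$ of $H$ is the product of the groups $(B_i^\theta)^\circ$. We attach to each block a pair $(S_i,u_i)$, given by Lemma \ref{lemma diagonal} for two exchanged factors, by Proposition \ref{proposition simple} for an active simple block, and equal to $(\widehat B_i,1)$ for an inactive one.

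These choices can be made $W$-equivariantly. The stabilizer of $B_i$ in $W$ acts on $\widehat B_i$ by pinned automorphisms which commute with $\alpha$. Such automorphisms clearly preserve $(S_i,u_i)$ in the first and third cases. In the second case they belong to $\{1,\alpha\}$, even in type $D_4$, so they preserve $(S_i,u_i)$ as well. It is thus enough to make the choice for one block in each $W$-orbit and to transport it.

Let $u$ be the image of $(u_i)$ in $\hG$. Let $S$ be the product of the image of $\prod S_i$ with the group $\{z\alpha(z),\ z\in Z(\hG)\}$. All the assertions are then clear except admissibility.

By pullback from the blocks and Lemma \ref{lemma product}, the group $\prod S_i$ is admissible for $(G_{\ad},\overline H)$. Let $V$ be an irreducible representation of $\hG$ with $(V^*)^S\neq0$. Its central character $\epsilon\in\pi_1(G)$ is $\theta$-fixed, because $\alpha=-\theta$ on $\pi_1(G)$. The complex $\cS_V$ is supported on the component $\Gr_G^\epsilon$, which we identify with a component of $\Gr_{G_{\ad}}$.

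We claim that $\Gr_H$ and $\Gr_{\overline H}$ have the same intersection with this component. Let $T$ be the centralizer of a maximal torus of $H$. A Schubert cell of $\Gr_{\overline H}$ in the component is attached to some $\mu\in X_*(T_{\ad})^\theta$. This cocharacter has a unique lift to $X_*(T)$ of class $\epsilon$. By uniqueness the lift is $\theta$-fixed, so it is a cocharacter of $H$. Its cell in $\Gr_H$ maps onto the cell of $\mu$, since $H\to\overline H$ is a central quotient. This proves the claim.

Period classes of $V$ for the adjoint pair therefore pull back to period classes for $(G,H)$, with the same period vectors. So $(V^*)^S$ consists of period vectors.
\end{proof}

\begin{theorem}\label{theorem semisimple}
Let $(G,H)$ be any symmetric pair and $\pi$ an irreducible distinguished representation. Then $\varphi_{\pi^*}=\varphi_\pi$. More precisely, there is $g\in\hG$ such that $\Ad(g)\circ\alpha$ is the identity on the image of $\varphi_\pi$ and on the inactive factors of $\hG$.
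\end{theorem}
\begin{proof}
By Theorem \ref{theorem criterion} and Proposition \ref{proposition descent}, the automorphism $\Ad(u^{-1})\circ\alpha$ is the identity on the image of a conjugate of $\varphi_{\pi^\vee}$ and on the inactive factors. We conjugate it by $C$ and then by a suitable element of $\hG$.
\end{proof}

\section{Invariance of the $L$-packet}\label{section packets}

Outside the tempered case the semisimple parameter does not determine the $L$-packet. In this section we recover the missing information from the standard module.

\subsection{Reminder on the Langlands classification}

An irreducible representation $\pi$ corresponds to a triple $(M,\tau,\nu)$, unique up to $G(F)$-conjugacy. Here $M$ is a Levi subgroup, $\tau$ is an irreducible tempered representation of $M(F)$, and $\nu\in X^*(M)_F\otimes\mathbb{R}$ is regular. If $P$ is the parabolic subgroup with Levi factor $M$ for which $\nu$ is positive, then $\pi$ is the unique irreducible quotient of $\mathrm{Ind}_P^G(\tau_\nu)$. The triple of $\pi^\vee$ is $(M,\tau^\vee,-\nu)$, so that of $\pi^*$ is $(\theta M,\tau^\vee\circ\theta,-\theta\nu)$.

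We view $\nu$ as a real cocharacter of $Z(\widehat M)^W$. Through ${}^LM\to\LG$, the pair $(\varphi_{\tau_\nu},\nu)$ defines a $\hG$-conjugacy class
\[\tphi_\pi=(\varphi_\pi,\nu).\]
The properties recalled in Section \ref{subsection FS} give $\tphi_{\pi^*}=\alpha(\tphi_\pi)$.

\begin{definition}
The \emph{$L$-packets} of $G(F)$ are the fibres of $\pi\mapsto\tphi_\pi$.
\end{definition}

\begin{remark}\label{remark packets}
Suppose that a local Langlands correspondence attaches to each tempered $\tau$ a bounded parameter $\phi$ on $W\times\SL_2(\mathbb{C})$, that
\[\varphi_\tau(w)=\phi(w,\mathrm{diag}(|w|^{1/2},|w|^{-1/2})),\]
and that the correspondence is extended by the Langlands classification. This is the case, for instance, for inner forms of $\GL_n$ over $p$-adic fields (\cite{HKW}). Then its fibres are exactly our $L$-packets. Indeed, polar decomposition recovers from $\varphi_\tau$ both $\phi|_W$ and the restriction of $\phi$ to the diagonal torus. The latter determines the homomorphism from $\SL_2(\mathbb{C})$ to the centralizer of $\phi(W)$ up to conjugacy.
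\end{remark}

\subsection{Distinction of standard modules}

Let $(M,\tau,\nu)$ be the triple of $\pi$. Write $\nu=\nu_0+\nu_1+\nu_2$ according to the centre of $G$ and the factors $G_1$ and $G_2$. Let $P_1=M_1U_1$ be the parabolic subgroup defined by $\nu_1$, so that $M_1=MG_2$. Let $\sigma$ be the irreducible representation of $M_1(F)$ with triple $(M,\tau,\nu)$. By induction in stages, $\pi$ is a quotient of $\mathrm{Ind}_{P_1}^G(\sigma)$.

\begin{proposition}\label{proposition standard}
Suppose that $(G,H)$ is almost tempered and that $\pi$ is distinguished. After conjugating the triple, $M_1$ is $\theta$-stable, $\theta\nu_1=-\nu_1$, and $\sigma$ is distinguished by $H\cap M_1$.
\end{proposition}
\begin{proof}
The group $H(F)$ has finitely many orbits on $P_1(F)\backslash G(F)$ (\cite[Section 6]{HW}), and one of them carries a non-zero invariant linear form. After conjugating the triple, Frobenius reciprocity gives a non-zero linear form $\lambda$ on $\sigma$ such that
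\begin{equation}\label{equation Mackey}
\lambda\circ\sigma(h)=\delta_{H\cap P_1}(h)\,\delta_{P_1}(h)^{-1/2}\lambda\qquad\text{for }h\in(H\cap P_1)(F).
\end{equation}
By \cite[Lemma 2.4]{HW}, the group $P$ contains a $\theta$-stable maximal split torus $A$. Conjugating the triple by $P(F)$, we may assume that $A\subset M$. We identify real characters and cocharacters of $A$ by a scalar product invariant under $\theta$ and the Weyl group. Put
\[L=M_1\cap\theta M_1,\qquad N=M_1\cap\theta U_1,\qquad\xi=\nu_1+\theta\nu_1 .\]
Then $\xi$ is a real cocharacter of $A\cap H\cap G_1$ which is central in $L$. We shall show that $\xi=0$.

Let $R$ be the unipotent radical of $P_1\cap\theta P_1$. The group $R^\theta$ is connected, hence contained in $H$. The quotient of $R$ by $U_1\cap\theta U_1$ is $N\times\theta N$. Since $2$ is invertible in $F$, it follows that the projection $R^\theta(F)\to N(F)$ is surjective. So $\lambda$ factors through the normalized Jacquet module $r_N(\sigma)$. By (\ref{equation Mackey}), this module has a central exponent whose real part $\chi$ satisfies
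\[\langle\chi,\xi\rangle=\tr(\xi\mid\mathfrak{r}^\theta)-\tfrac12\tr(\xi\mid\mathfrak{u}_1\oplus\mathfrak{n}).\]
Here $\tr(\xi\mid\cdot)$ denotes the sum of the weights of $\xi$, a real number.

We first bound this quantity from above. The roots of $A$ in $\mathfrak{u}_1\oplus\mathfrak{n}$ which are not in $\mathfrak{r}$ are those positive on $\nu_1$ and negative on $\theta\nu_1$. They are permuted by $-\theta$, so their sum vanishes on $\xi$. Hence
\[\langle\chi,\xi\rangle=\tr(\xi\mid\mathfrak{r}^\theta)-\tfrac12\tr(\xi\mid\mathfrak{r}).\]
Two distinct roots exchanged by $\theta$ contribute zero to this difference. A $\theta$-fixed root occurs in $\mathfrak{r}$ exactly when it is positive on $\xi$. We may therefore replace $\mathfrak{r}$ by the sum of the root spaces positive on $\xi$, which gives
\[\langle\chi,\xi\rangle=2\rho_H(\xi)-\rho_G(\xi)\leq0 .\]
The inequality of Definition \ref{definition almost tempered} extends to real cocharacters by homogeneity and continuity.

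We now bound it from below. The representation $\sigma$ is a quotient of $\mathrm{Ind}_{P\cap M_1}^{M_1}(\tau_\nu)$. This induction involves only roots of $G_2$, whereas $N\subset M\cap G_1$, so it commutes with $r_N$. By Casselman's criterion for the tempered representation $\tau$, the $G_1$-component of $\chi$ is $\nu_1+\mu$, where $\mu$ is a non-negative combination of the roots of the split centre of $L$ in $N$. These roots vanish on $\nu_1$ and are positive on $\theta\nu_1$. Hence
\[\langle\chi,\xi\rangle=\tfrac12\langle\xi,\xi\rangle+\langle\mu,\theta\nu_1\rangle\geq\tfrac12\langle\xi,\xi\rangle .\]

The two bounds force $\xi=0$. So $\theta P_1$ is opposite to $P_1$, the group $M_1$ is $\theta$-stable, and $H\cap P_1=H\cap M_1$. This last group is reductive, and $\delta_{P_1}\circ\theta=\delta_{P_1}^{-1}$ on $M_1(F)$. Both characters in (\ref{equation Mackey}) are thus trivial.
\end{proof}

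\subsection{The conjecture of Lapid and Prasad}

\begin{theorem}\label{theorem packets}
Let $(G,H)$ be a symmetric pair and $\pi$ an irreducible distinguished representation. Suppose that $\pi$ is tempered, or that $(G,H)$ is almost tempered. Then the $L$-packet of $\pi$ is stable under $\pi'\mapsto\pi'^\vee\circ\theta$.
\end{theorem}
\begin{proof}
We must show that $\tphi_{\pi^*}=\tphi_\pi$. For tempered $\pi$ this is Theorem \ref{theorem semisimple}.

In the second case take $\sigma$ as in Proposition \ref{proposition standard}. The representations $\pi$ and $\sigma$ have the same triple, and so do $\pi^*$ and $\sigma^*$. It is therefore enough to prove that $\tphi_{\sigma^*}=\tphi_\sigma$.

Apply Theorem \ref{theorem semisimple} to $(M_1,\theta)$, for which the factors of $G_2$ are still inactive. We obtain an automorphism $\Ad(g)\circ\alpha$ of ${}^LM_1$ which fixes $\varphi_\sigma$ and $\nu_2$. It acts by $-\theta$ on the cocharacters of $Z(\widehat M_1)$, so it fixes $\nu_1$. The central character of $\pi$ is trivial on the central elements of $G(F)$ which lie in $H(F)$. Hence $\theta\nu_0=-\nu_0$, and $\nu_0$ is fixed too. So the automorphism fixes the pair $(\varphi_\sigma,\nu)$, as required.
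\end{proof}

\section{The Galois case}\label{section Galois}

Let $H$ be a connected reductive $F$-group, $E/F$ a quadratic extension, and $G=\mathrm{Res}_{E/F}H_E$. For $w\in W$ put $\varepsilon(w)=0$ if $w\in W_E$ and $\varepsilon(w)=1$ otherwise. We have $\hG=\hH\times\hH$, and $w$ acts through its action on $\hH$, followed by the exchange of factors when $\varepsilon(w)=1$. The subgroup
\[\{(g,Cg),\ g\in\hH\}\rtimes Q\subset\LG\]
is the $L$-group of Prasad's opposition group $H^{\op}$. A parameter of $G$ is a \emph{base change from $H^{\op}$} if a conjugate of it takes its values in this subgroup.

Let $z=t^2=2\rho(-1)\in Z(\hH)$. Prasad's character $\omega$ is the quadratic character of $H(F)$ attached to the cocycle $w\mapsto z^{\varepsilon(w)}$ (\cite[Section 8]{Pr}). For $H=\GL_n$ it is $(\omega_{E/F}\circ\det)^{n-1}$. In the proof below it arises from the element $t$ in (\ref{equation dagger}).

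\begin{theorem}\label{theorem Galois}
Let $\pi$ be an irreducible representation of $H(E)$.
\begin{enumerate}
\item If $\Hom_{H(F)}(\pi,\mathbb{C})\neq0$ or $\Hom_{H(F)}(\pi,\omega)\neq0$, then the contragredient and the Galois conjugate of $\pi$ lie in the same $L$-packet.
\item If $\Hom_{H(F)}(\pi,\omega)\neq0$, then $\varphi_\pi$ is a base change from $H^{\op}$.
\end{enumerate}
\end{theorem}
\begin{proof}
Suppose first that $\Hom_{H(F)}(\pi,\mathbb{C})\neq0$. Then (1) follows from Example \ref{example Galois} and Theorem \ref{theorem packets}. The group of Proposition \ref{proposition descent} is here $S=\{(g,g^\dagger)\}$, which is stable under $C$. So $\varphi_\pi$ is conjugate into $S\rtimes Q$ by Theorem \ref{theorem criterion}.

Conjugation by $(1,t^{-1})$ sends $(g,g^\dagger)w$ to $(g,Cg)w$ if $\varepsilon(w)=0$, and to $(gt,C(gt)z)w$ if $\varepsilon(w)=1$. Thus the parameter of a distinguished representation has a conjugate of the form
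\begin{equation}\label{equation shape}
w\longmapsto(g_w,C(g_w)z^{\varepsilon(w)})\,w .
\end{equation}

Now suppose that $\Hom_{H(F)}(\pi,\omega)\neq0$, and assume for the moment that $H_{\mathrm{der}}$ is simply connected. Then $Z(\hH)$ is dual to the torus $D=H/H_{\mathrm{der}}$, and $\omega$ comes from a character of $D(F)$. Extend it to a unitary character $\chi$ of $D(E)$, with cocycle $(b_1,b_2)$. After changing this cocycle by a coboundary we have $b_1b_2=z^\varepsilon$.

The character $\chi\cdot(\chi\circ\theta)$ has cocycle $(z^\varepsilon,z^\varepsilon)$, which is the coboundary of $(z,1)$. So $\chi^*=\chi$. Since $\pi\otimes\chi$ is distinguished, assertion (1) follows from the case already treated. Dividing (\ref{equation shape}) for $\pi\otimes\chi$ by $(b_1,b_2)$, we find that $\varphi_\pi$ has cocycle $(gb_1^{-1},C(g)b_1)$. As $C$ inverts the centre, this proves (2).

For a general $H$, choose a central extension $H'\to H$ by an induced torus $Z$, with $H'_{\mathrm{der}}$ simply connected. The pullback of $\omega$ is Prasad's character of $H'$, so both assertions hold for the pullback of $\pi$. Each of them provides a conjugating element $g'\in\hH'\times\hH'$, which we must bring into $\hH\times\hH$. Let $(n_1,n_2)$ be its image in $\widehat Z\times\widehat Z$. The groups of $W$-fixed points of $\widehat Z$ and of $\widehat Z\times\widehat Z$ are connected, so their elements lift to $W$-fixed central elements.

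In (1), both parameters come from $G$, so $(n_1,n_2)$ is $W$-fixed. We divide $g'$ by a $W$-fixed central lift of it.

In (2), the coboundary of $(n_1,n_2)$ takes values of the form $(n,n^{-1})$, so $n_1n_2$ is $W$-fixed. Lift it to $\zeta\in Z(\hH')^W$. Conjugation by $(\zeta,1)$ preserves the $L$-group of $H'^{\,\op}$, and so does conjugation by $(y,y^{-1})$ for $y\in Z(\hH')$. Dividing $g'$ by $(\zeta,1)$ and by a suitable $(y,y^{-1})$ gives an element of $\hH\times\hH$, as required.
\end{proof}

\end{document}
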